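\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THM}{Theorem}
\newtheorem{COR}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Polynomial Integrals on Flat Tori]{The Classification of Polynomial Integrals\\ of Natural Systems on Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A natural system on a flat torus describes a point moving in a periodic potential. According to a conjecture going back to work of Bialy, Kozlov and Treshchev in the 1980s, if such a system on a two-dimensional torus has a first integral polynomial in the momenta and independent of the energy, then it has one of degree at most two. This was known for trigonometric polynomials and for integrals of degree at most five.

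We prove the conjecture in every degree, for all smooth real potentials. We also determine the whole algebra of polynomial integrals in every dimension: it is generated by linear momenta and by the energies of the mutually orthogonal subsystems. The proof attaches a linear web to the potential and controls its complex singularities through the barycenters of this web, which are weighted analogues of those of Pereira and Pirio.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Natural systems and polynomial integrals}
Let $\T=\R^n/\Lambda$ be a torus with the Euclidean metric and let $V:\T\to\R$ be a $C^\infty$ function. The {\it natural system} with potential $V$ has Hamiltonian and vector field
\[
H=\tfrac12|p|^2+V(q),\qquad X=p\cdot\partial_q-\nabla V\cdot\partial_p .
\]
A {\it polynomial integral} is an element $F\in C^\infty(\T,\C)[p]$ such that $XF=0$.

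We normalize $V$ to have mean zero and write $V=\sum\widehat V(\xi)e^{i\xi\cdot q}$, where $\xi$ runs over $\Lambda^*=\{\xi\mid \xi\cdot\Lambda\subset2\pi\Z\}$. The {\it spectrum} of $V$ is the set $\Sigma=\{\xi\mid\widehat V(\xi)\ne0\}$. Two vectors form an {\it oblique pair} if they are neither parallel nor orthogonal.

\subsection{Classification on two-dimensional tori}
Suppose that $n=2$. If $\Sigma$ lies on a line through the origin, there is an integral of degree one. If it lies on two orthogonal such lines, the variables separate and there is an integral of degree two independent of $H$. The conjecture on the degrees of irreducible integrals (see \cite{DK,DKT}) predicts that no other potential admits a polynomial integral independent of $H$.

Kozlov and Treshchev \cite{KT} proved this when $V$ is a trigonometric polynomial. Their argument starts from the vertices of the convex hull of $\Sigma$, so it needs a finite spectrum. General potentials have been studied one degree at a time. Degrees three and four are treated by Bialy \cite{Bialy}, Denisova and Kozlov \cite{DK}, and Denisova, Kozlov and Treshchev \cite{DKT}. Degree five is treated by Mironov \cite{Mironov}. In higher degree, the results known to us concern special spectra, as in \cite{DKT}. Our first theorem settles the conjecture.

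\begin{THM}\label{T:two}
Let $V$ be a smooth real potential on a flat two-dimensional torus. If its spectrum contains an oblique pair, then every polynomial integral is a polynomial in $H$.
\end{THM}

Both hypotheses on $V$ are needed. Let $\wp$ be the Weierstrass function with periods $1$ and $\tau\in i\R$. After removal of the center of mass, the Calogero--Moser potential
\[
\wp(q_1-q_2+s)+\wp(q_2-q_3+s)+\wp(q_3-q_1+s)
\]
lives on a two-dimensional torus, and it has a cubic integral for $s=0$ and for $s=\tau/3$. In the first case it is real but singular. In the second it is smooth but not real. Note also that our integrals are defined on all energy levels at once; the corresponding question for the geodesic flow of an arbitrary metric on the torus is not addressed here.

\subsection{Linear webs and barycenters}
One step of the proof has a parallel in web geometry. In their classification of exceptional CDQL webs, Pereira and Pirio \cite{PP} use the vanishing of the curvature, which is a sum over the $3$-subwebs. They observe that its polar part along the tangency of two foliations depends on all the remaining foliations only through their {\it barycenter} \cite[Theorem 1]{PP}. This gives a constraint whose form does not depend on the number of foliations.

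A similar mechanism is present in our problem. An additional integral forces $V$ to be a finite sum $v_1+\cdots+v_k$ of functions constant along the foliations of a linear web $\mathcal L_1\boxtimes\cdots\boxtimes\mathcal L_k$ on $\T$. It also imposes a relation given by a sum over the $2$-subwebs. Choose orthonormal coordinates in which $\mathcal L_1=[dx]$ and $\mathcal L_j=[\kappa_jdx+dy]$ for $j\geq2$. The $\mathcal L_1$-barycenter of $\mathcal L_2,\dots,\mathcal L_k$, taken with masses $v_2,\dots,v_k$, is the foliation
\begin{equation}\label{E:bary}
[\,b\,dx+U\,dy\,],\qquad b=\sum_{j\ge2}\kappa_jv_j,\qquad U=\sum_{j\ge2}v_j .
\end{equation}
We will see that, in this relation, the coefficient of the primitive of $v_1$ is $b$. Division by the Fourier coefficients of $b$ proves that $V$ is analytic and that its nearest complex singularities are poles. They lie on leaves along which $b$ vanishes. None of this depends on $k$ or on the degree of the integral.

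\subsection{From barycenters to mirrors}
Since $b_y=U_x$, the vanishing of $b$ on a leaf implies that $U$ is symmetric about that leaf to first order. The next result, which is local and holds for complex potentials, gives the symmetry to all orders.

Let $\mathcal M$ be the ring of functions $x^{-a}f(x,y)$, where $a\in\mathbb N$ and $f$ is holomorphic on $\{|x|<\epsilon,\ |\im y|<\epsilon\}$ and has a fixed real period in $y$.

\begin{THM}\label{T:mirror}
Let $V=v(x)+U(x,y)\in\mathcal M$. Suppose that $v$ has a pole at $0$, and that $U$ is holomorphic, has mean zero in $y$ and satisfies $U_x\not\equiv0$. If there is an integral $F\in\mathcal M[\log x][p_x,p_y]$ with $dF\wedge dH\not\equiv0$, then $V(-x,y)=V(x,y)$.
\end{THM}

A related symmetry theorem, for commuting differential operators with inverse square singularities along hyperplanes, is due to Taniguchi \cite{Taniguchi}. The principle that branching of complex trajectories obstructs integrability is classical, see \cite{Kozlov}.

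The poles of a real potential come in conjugate pairs, and we will see that two conjugate mirrors are incompatible with an oblique pair. Only entire potentials are left, and they are excluded by a degeneration at imaginary infinity.

\subsection{Classification in arbitrary dimension}
Let $\Sigma_1,\dots,\Sigma_r$ be the classes of the equivalence relation on $\Sigma$ generated by non-orthogonality, and let $E_a$ be the span of $\Sigma_a$. We get an orthogonal decomposition $\R^n=E_0\oplus E_1\oplus\cdots\oplus E_r$, where $E_0=\Sigma^\perp$. If $p_a$ is the component of $p$ in $E_a$, the partial energies
\[
H_a=\tfrac12|p_a|^2+\sum_{\xi\in\Sigma_a}\widehat V(\xi)e^{i\xi\cdot q},\qquad a=1,\dots,r,
\]
are integrals, and so are the coordinates of $p_0$.

\begin{THM}\label{T:all}
For every smooth real potential on a flat torus, the algebra of polynomial integrals is generated by $H_1,\dots,H_r$ and the coordinates of $p_0$.
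\end{THM}

Counting generators extends the theorem of \cite{KT}, for polynomial integrals, to all smooth potentials.

\begin{COR}
There are $n$ independent polynomial integrals if and only if the spectrum lies on pairwise orthogonal lines through the origin.
\end{COR}

For particles on a circle, the frequencies of two pair interactions are non-orthogonal as soon as the pairs share a particle. This gives a second consequence.

\begin{COR}
Consider particles of arbitrary positive masses on a circle, with potential $\sum_{i<j}u_{ij}(q_i-q_j)$, where the $u_{ij}$ are smooth and real. If the non-constant $u_{ij}$ define a connected graph on the set of particles, then every polynomial integral is a polynomial in the energy and the total momentum.
\end{COR}

\subsection{Plan of the paper}
Section \ref{S:web} constructs the web. Section \ref{S:bary} uses its barycenters to continue the potential to the complex domain. Theorem \ref{T:mirror} is proved in Section \ref{S:mirror}, and Section \ref{S:entire} completes the proof of Theorem \ref{T:two}. Theorem \ref{T:all} is deduced from it in Section \ref{S:all}.

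\section{The linear web of an integrable potential}\label{S:web}

The constraints of this section are the first two orders of the perturbation theory used in \cite{KT,DK}. We include their proofs.

\subsection{The leading term}
The even and odd parts in $p$ of an integral are integrals. We may therefore consider integrals $F=\sum_{j\ge0}F^{(j)}$, with $F^{(j)}$ homogeneous of degree $N-2j$ and equal to zero if $2j>N$. The equation $XF=0$ reads
\begin{equation}\label{E:rec}
p\cdot\partial_qF^{(0)}=0,\qquad p\cdot\partial_qF^{(j+1)}=Q^{(j)}:=\nabla V\cdot\partial_pF^{(j)} .
\end{equation}
Fix a norm on the polynomials in $p$ of degree at most $N+1$.

\begin{lemma}\label{L:basic}
The leading term $P=F^{(0)}$ has constant coefficients. Moreover there is a constant $C$ such that $|\widehat{F^{(j+1)}}(\xi)|\le C\,|\widehat{Q^{(j)}}(\xi)|$ for all $\xi\ne0$.
\end{lemma}
\begin{proof}
On the Fourier coefficient of index $\xi$, the operator $p\cdot\partial_q$ is multiplication by $i\,\xi\cdot p$. For $\xi\neq0$ it is injective, and compactness of the unit sphere gives $|(\xi\cdot p)G|\ge c|\xi||G|$ with $c>0$.
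\end{proof}

Suppose that Theorem \ref{T:two} fails. Take an integral of minimal degree $N$ among those which are not polynomials in $H$, and keep its part of the same parity as $N$. By minimality $P$ is not a multiple of a power of $|p|^2$, so it is not invariant under rotations. We are thus in the following situation.

\medskip
\noindent$(*)$\quad {\it $n=2$, the spectrum contains an oblique pair, and $F$ is an integral as above for which $J=p_2\,\partial_{p_1}P-p_1\,\partial_{p_2}P$ is not zero.}
\medskip

Notice that $J\ne0$ implies $dF\wedge dH\not\equiv0$. We assume $(*)$ until the end of Section \ref{S:entire}, except in the proof of Theorem \ref{T:mirror}.

\subsection{The web and its quadratic relation}
Put $\xi^\perp=(-\xi_2,\xi_1)$, so that $(\xi\cdot\nabla P)(\xi^\perp)=J(\xi^\perp)$. Call the line $\R\xi$ {\it resonant} if $J(\xi^\perp)=0$. There are at most $N$ resonant lines. By (\ref{E:rec}),
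\begin{equation}\label{E:first}
(\xi\cdot p)\,\widehat{F^{(1)}}(\xi)=\widehat V(\xi)\,\xi\cdot\nabla P .
\end{equation}
Setting $p=\xi^\perp$ shows that $\Sigma$ is contained in the resonant lines. Hence
\[
V=\sum_{i=1}^kv_i(e_i\cdot q),
\]
where the $e_i$ are pairwise non-parallel unit vectors and the $v_i$ are non-zero real periodic functions of mean zero. The foliations $\mathcal L_i=[e_i\cdot dq]$ form the linear web of $V$. By $(*)$, {\it each $e_i$ belongs to an oblique pair $(e_i,e_j)$}. This is clear for $k=2$, and for $k\ge3$ it holds because at most one $e_j$ is orthogonal to $e_i$.

Let $w_i$ be the primitive of $v_i$ of mean zero. We also regard $v_i$ and $w_i$ as functions on $\T$.

\begin{prop}\label{P:quad}
The Fourier series of
\[
K=\sum_{i<j}c_{ij}\,w_iw_j,\qquad c_{ij}=\frac{e_i\cdot e_j}{\det(e_i,e_j)^2},
\]
is supported on the resonant lines.
\end{prop}
\begin{proof}
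Let $\gamma\in\Lambda^*$ lie on no resonant line. Take the coefficient of index $\gamma$ in (\ref{E:rec}) for $j=1$ and put $p=\gamma^\perp$. Since $\widehat V(\gamma)=0$, formula (\ref{E:first}) gives
\[
\sum_{\xi+\xi'=\gamma}\widehat V(\xi)\widehat V(\xi')\ \xi'\cdot\partial_p\Big(\frac{\xi\cdot\nabla P}{\xi\cdot p}\Big)\Big|_{p=\gamma^\perp}=0 ,
\]
a finite sum over non-parallel $\xi,\xi'\in\Sigma$. Here $\xi\cdot\gamma^\perp=-\xi'\cdot\gamma^\perp=\pm\det(\xi,\xi')$. When the terms $(\xi,\xi')$ and $(\xi',\xi)$ are added, the second derivatives of $P$ cancel. We are left with
\[
-J(\gamma^\perp)\sum_{\{\xi,\xi'\}}\widehat V(\xi)\widehat V(\xi')\frac{\xi\cdot\xi'}{\det(\xi,\xi')^2}=0 .
\]
As $\widehat v_j(s)=is\,\widehat w_j(s)$, the left-hand side equals $J(\gamma^\perp)\widehat K(\gamma)$.
\end{proof}

\section{Barycenters: from real to complex}\label{S:bary}

\subsection{The barycenter relation}
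Single out any one of the foliations and call it $\mathcal L_1$. Take orthonormal coordinates $(x,y)$ with $x=e_1\cdot q$, and write frequencies as $\xi=(\zeta,\eta)$. For $j\ge2$ put $e_j=(\cos\theta_j,\sin\theta_j)$ and $\kappa_j=\cot\theta_j$. The $\kappa_j$ are distinct and not all zero, and
\[
\vartheta=\max_{j\ge2}|\cos\theta_j|\in(0,1).
\]
The leaves of $\mathcal L_1$ are closed. Thus every function on $\T$ is periodic in $y$ and expands as $f=\sum_\eta f_\eta(x)e^{i\eta y}$. For the functions $U$ and $b$ of (\ref{E:bary}) we have $U_0=b_0=0$ and
\begin{equation}\label{E:modes}
U_\eta=\sum_{j\ge2}\widehat V(\kappa_j\eta,\eta)\,e^{i\kappa_j\eta x},\qquad
b_\eta=\sum_{j\ge2}\kappa_j\widehat V(\kappa_j\eta,\eta)\,e^{i\kappa_j\eta x},
\end{equation}
where $\widehat V=0$ outside $\Lambda^*$. In particular $b_\eta\not\equiv0$ for some $\eta\ne0$.

\begin{prop}\label{P:bary}
Let $R=\sum_{2\le j<l}c_{jl}w_jw_l$. For every $\eta\ne0$ the function $K_\eta$ is a trigonometric polynomial, and
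\begin{equation}\label{E:key}
b_\eta\,w_1=i\eta\,(K_\eta-R_\eta).
\end{equation}
\end{prop}
\begin{proof}
A line through the origin has at most one point of ordinate $\eta$, so the first assertion follows from Proposition \ref{P:quad}. Next, $K=w_1S+R$ with $S=\sum_{j\ge2}c_{1j}w_j$. Since $c_{1j}\sin\theta_j=\kappa_j$, we have $S_y=b$.
\end{proof}

\subsection{Analyticity}
For $\sigma>0$ and $L\ge0$ set $\psi(t)=\exp\min(\sigma t,L)$. This weight is non-decreasing, and $\psi(t+t')\le\psi(t)\psi(t')\le\psi(t)e^{\sigma t'}$. For $f=\sum\widehat f(\zeta)e^{i\zeta x}$ define
\[
\|f\|_{s,L}=\sup_\zeta|\widehat f(\zeta)|\,(1+|\zeta|)^s\,\psi(|\zeta|).
\]

\begin{lemma}\label{L:div}
Let $g$ be a non-zero trigonometric polynomial with frequencies in a coset of $\omega\Z$. There are $d\in\mathbb N$ and $\sigma_0>0$ such that, for $s\ge1$, $\sigma\le\sigma_0$ and every smooth $f$ of period $2\pi/\omega$,
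\[
\|f\|_{s,L}\le C\,\|gf\|_{s+d,L},
\]
where $C$ depends only on $g$ and $s$.
\end{lemma}
\begin{proof}
Multiplication by a fixed exponential changes the norms by a bounded factor. After factoring $g$, we may thus assume that $g=e^{i\omega x}-z_0$. If $|z_0|\ne1$, the Fourier coefficients of $1/g$ decay exponentially, and multiplication by $1/g$ is uniformly bounded for small $\sigma$. If $|z_0|=1$, the coefficients $a_m$ of $f$ and $a'_m$ of $gf$ satisfy $a'_m=a_{m-1}-z_0a_m$. Since $a_m\to0$ as $|m|\to\infty$, we get
\[
|a_m|\le\sum_{l>m}|a'_l|\qquad\text{and}\qquad|a_m|\le\sum_{l\le m}|a'_l| .
\]
Use the first bound for $m\ge0$ and the second for $m<0$. This gives the estimate with $d=1$.
\end{proof}

\begin{prop}\label{P:analytic}
The functions $v_i$ are real analytic.
\end{prop}
\begin{proof}
For each of the $k$ choices of $\mathcal L_1$, fix $\eta$ with $b_\eta\not\equiv0$. If $\Lambda^*\cap\R e_1=\Z\omega e_1$, the frequencies of $b_\eta$ lie in a coset of $\omega\Z$. Take $d$ and $\sigma_0$ in Lemma \ref{L:div} valid for all these $b_\eta$. Put $s=d+1$ and $\sigma=1/Z$, where $Z$ is large, and let $M_L=\max_i\|w_i\|_{s,L}$. This is a finite continuous function of $L$.

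The coefficient of $R_\eta$ of index $\zeta$ is a sum of at most $k^2$ terms $c_{jl}\widehat w_j(t)\widehat w_l(t')$ with $te_j+t'e_l=(\zeta,\eta)$. We have $|t|+|t'|\ge|\zeta|$. Since $e_1$ is parallel to neither $e_j$ nor $e_l$, we also have $|t|,|t'|\ge c|\zeta|$ when $|\zeta|$ is large. For such $\zeta$ the polynomial $K_\eta$ does not contribute to (\ref{E:key}). Therefore, for $|\zeta|\ge Z$,
\[
|\widehat{b_\eta w_1}(\zeta)|(1+|\zeta|)^{s+d}\psi(|\zeta|)\le C(1+|\zeta|)^{d-s}M_L^2\le CZ^{-1}M_L^2 .
\]
For $|\zeta|\le Z$ the left-hand side is at most $e\,\|b_\eta w_1\|_{s+d,0}$. Lemma \ref{L:div} now gives
\[
M_L\le C_1+C_2Z^{-1}M_L^2,
\]
with constants $C_1\ge M_0$ and $C_2$ independent of $L$ and $Z$. If $Z>4C_1C_2$, this excludes the value $M_L=2C_1$. By continuity $M_L<2C_1$ for all $L$. Letting $L\to\infty$, we see that the Fourier coefficients of the $w_i$ decay exponentially.
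\end{proof}

\subsection{The nearest singularities}
Let $\rho_i\in(0,\infty]$ be the largest number such that $v_i$ extends holomorphically to the strip $|\im x|<\rho_i$.

\begin{prop}\label{P:pole}
Suppose that $\rho_1=\min_i\rho_i$ is finite. Then there are $\rho'>\rho_1$ and $\epsilon>0$ such that:
\begin{enumerate}
\item $U$ is holomorphic on $\Omega=\{|\im x|<\rho',\ |\im y|<\epsilon\}$;
\item $v_1$ is meromorphic on $|\im x|<\rho'$ and has a pole $c$ with $|\im c|=\rho_1$;
\item for every such pole, $b$ vanishes on the leaf $x=c$, and the coefficients of $F$ belong to $\mathcal M[\log x]$ once $c$ is translated to the origin.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\rho'>\rho_1$ and $\epsilon$ with $\vartheta\rho'+\epsilon<\rho_1$. Then $v_2,\dots,v_k$ are holomorphic on $\Omega$, and so are $U$, $b$ and $R$. The right-hand side of (\ref{E:key}) is thus holomorphic for $|\im x|<\rho'$. It follows that $w_1$ is meromorphic there and that all the $b_\eta$ vanish at its poles. By periodicity and the definition of $\rho_1$, some pole satisfies $|\im c|=\rho_1$.

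It remains to deal with $F$. A function on $\T$ extends holomorphically to the tube $\Omega_0=\{|\im x|<\rho_1,\ |\im y|<\epsilon\}$ if and only if its Fourier series converges absolutely there. By Lemma \ref{L:basic} and induction, every $F^{(j)}$ extends to $\Omega_0$.

Translate $c$ to $0$, shrink $\epsilon$, and fix a branch of $\log x$ on the half-disc coming from $\Omega_0$. Write $F^{(j+1)}=\sum_{a=0}^df_ap_x^ap_y^{d-a}$. Equation (\ref{E:rec}) takes the form
\[
\partial_yf_a+\partial_xf_{a-1}=r_a\quad(0\le a\le d+1),\qquad f_{-1}=f_{d+1}=0,
\]
where $r_a\in\mathcal M[\log x]$ by induction on $j$. The mean of $f_a$ in $y$ is a primitive in $x$ of the mean of $r_{a+1}$. The rest of $f_a$ is the primitive in $y$, of mean zero, of $r_a-\partial_xf_{a-1}$. Both operations preserve $\mathcal M[\log x]$, and we conclude by induction on $a$.
\end{proof}

\section{Poles are mirrors}\label{S:mirror}

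In the first three subsections the hypotheses are those of Theorem \ref{T:mirror}.

\subsection{Collision coordinates}
Let $m\ge1$ be the order of the pole of $v$, and let $\alpha=2/(m+2)\in(0,1)$. Set
\[
h=\tfrac12p_x^2+v(x),\qquad t=\int_0^x\frac{dx}{\sqrt{2h-2v(x)}}\,,
\]
the integral being taken at fixed $h$. Then $t=c_1x^{1/\alpha}(1+O(x))$ with a constant $c_1\ne0$, and the coefficients of the series are polynomials in $h$. Inverting it, we obtain
\[
x=\chi_h(t^\alpha),\qquad p_x=\partial_tx,\qquad\chi_h(z)=c_2z+O(z^2).
\]
Here $c_2\ne0$ is constant and $\chi_h$ is a convergent series with coefficients in $\C[h]$. Since $dt\wedge dh=dx\wedge dp_x$, the coordinates $(t,h,y,p_y)$ are canonical. With $W(t,h,y)=U(\chi_h(t^\alpha),y)$ we have $H=h+\frac12p_y^2+W$ and
\begin{equation}\label{E:field}
X=X_0+W_h\partial_t-W_t\partial_h-W_y\partial_{p_y},\qquad X_0=\partial_t+p_y\partial_y .
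\end{equation}
Notice that $W-U(0,y)$ contains only positive powers of $t$, and that all the coefficients of $W$ have mean zero in $y$.

Let $\mathcal O$ be the ring of holomorphic functions on $|\im y|<\epsilon$ with the given period. Let $\mathcal R$ be the ring of formal series
\[
\sum f_{\gamma,j}\,t^\gamma p_y^j,\qquad f_{\gamma,j}\in\mathcal O[h,\log t],
\]
in which $\gamma\in\frac1{m+2}\Z$ is bounded below and $j\in\Z$ is bounded above. It contains $F$ and $H$. Give the term $f_{\gamma,j}t^\gamma p_y^j$ the {\it weight} $j-\gamma$. An element of $\mathcal R$ has only finitely many terms of weight larger than a given number. Its {\it leading part} is the sum of its terms of highest weight. The operator $X_0$ is homogeneous of weight one, and the other terms of (\ref{E:field}) raise the weight by less than one.

\begin{lemma}\label{L:kernel}
The homogeneous elements of $\mathcal R$ killed by $X_0$ are the $\varphi(h)p_y^j$ with $\varphi\in\C[h]$.
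\end{lemma}
\begin{proof}
Such an element $G$ is a Laurent polynomial in $p_y$, and $(\partial_t+i\eta p_y)G_\eta=0$ for all $\eta$. For $\eta\ne0$ the highest power of $p_y$ shows that $G_\eta=0$. For $\eta=0$ we get $\partial_tG_0=0$.
\end{proof}

\begin{lemma}\label{L:normal}
There is $G\in\mathcal R$ with $XG=0$ whose leading part is a non-constant polynomial $\varphi(h)$.
\end{lemma}
\begin{proof}
The series $\varpi=p_y\big(1+2(h+W)/p_y^2\big)^{1/2}$ is a unit of $\mathcal R$ with leading part $p_y$. Since $\varpi^2=2H$, it is killed by $X$. By Lemma \ref{L:kernel} the leading part of $F$ is $\varphi(h)p_y^j$. If $\varphi$ is not constant, take $G=\varpi^{-j}F$. Otherwise replace $F$ by $F-\varphi\varpi^j$, which has lower weight, and start again. If no $G$ is ever produced, then $F$ is a Laurent series in $1/\varpi$ with constant coefficients. All $2\times2$ minors of the Jacobian matrix of $(F,H)$ then vanish in $\mathcal R$. As they are convergent series, this contradicts $dF\wedge dH\not\equiv0$.
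\end{proof}

\subsection{Absence of branching}

\begin{prop}\label{P:integer}
Only integer powers of $t$ occur in $W$.
\end{prop}
\begin{proof}
Write each $f\in\mathcal R$ as $f^{\rm int}+f^{\rm fr}$, according to whether $\gamma\in\Z$ or not. The decomposition of $W$ induces a decomposition $X=X^{\rm int}+X^{\rm fr}$, where $X^{\rm int}$ includes $X_0$ and preserves both summands of $\mathcal R$.

Suppose that $W^{\rm fr}$ is not zero, and let $t^\beta u(h,y)$ be its leading part. Take $G$ as in Lemma \ref{L:normal}. Since $\partial_t$ kills $\varphi(h)$, the terms $W^{\rm fr}_h\partial_tG$ and $W_y^{\rm fr}\partial_{p_y}G$ have weight less than $1-\beta$. Thus the leading part of $X^{\rm fr}G$ is $-\beta t^{\beta-1}u\varphi'$.

The equation $XG=0$ gives $X^{\rm int}G^{\rm fr}=-(X^{\rm fr}G)^{\rm fr}$. Hence $G^{\rm fr}\ne0$. By Lemma \ref{L:kernel} its leading part $\Theta$ is not killed by $X_0$, so $X_0\Theta=\beta t^{\beta-1}u\varphi'$. As $u$ has mean zero, there is $\eta\ne0$ with $u_\eta\ne0$, and
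\[
(\partial_t+i\eta p_y)\,\Theta_\eta=\beta t^{\beta-1}u_\eta\varphi'\ne0 .
\]
Let $j_0\le j_1$ be the smallest and largest exponents of $p_y$ in $\Theta_\eta$. The exponents of $t$ in $\Theta_\eta$ are not integers, so $\partial_t$ kills none of its coefficients. Consequently both $p_y^{j_0}$ and $p_y^{j_1+1}$ occur on the left-hand side. This is absurd, since the right-hand side does not involve $p_y$.
\end{proof}

\subsection{Proof of Theorem \ref{T:mirror}}
Let $\mu=e^{2\pi i\alpha}\ne1$, and consider the germ of biholomorphism $s_h(x)=\chi_h\big(\mu\,\chi_h^{-1}(x)\big)$. By Proposition \ref{P:integer},
\[
U(s_h(x),y)=U(x,y).
\]
Fix $y$ such that $U(\cdot,y)$ is not constant, and write $U(x,y)-U(0,y)=g(x)^a$, where $g$ is a local coordinate. Since $s_h'(0)=\mu$, we must have $g\circ s_h=\mu g$. Hence $s=s_h$ does not depend on $h$.

For fixed $h$ and $z=\chi_h^{-1}(x)$ we have
\[
\frac{dx^2}{2h-2v(x)}=dt^2=\alpha^{-2}z^m\,dz^2 .
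\]
This quadratic differential is invariant under $z\mapsto\mu z$ because $\mu^{m+2}=1$. Therefore
\[
s'(x)^2\big(h-v(x)\big)=h-v(s(x))\qquad\text{for all }h .
\]
It follows that $s'^2=1$ and $v\circ s=v$. As $s(0)=0$ and $s'(0)\ne1$, we get $s(x)=-x$. Both $v$ and $U$ are thus even in $x$.\qed

\subsection{Conjugate mirrors}

\begin{cor}\label{C:entire}
Under assumption $(*)$, all the $v_i$ are entire.
\end{cor}
\begin{proof}
Otherwise we may number the foliations so that Proposition \ref{P:pole} applies. Let $c$ be the pole it provides. Since $v_1$ is real, $\bar c$ is also a pole. We have $U_x\not\equiv0$ because some $\kappa_j$ is not zero. By Theorem \ref{T:mirror}, each of the entire functions $U_\eta$ in (\ref{E:modes}) is even about $c$ and about $\bar c$. It therefore has the period $2(c-\bar c)$, which is purely imaginary and non-zero. By linear independence of exponentials, only $\kappa_j=0$ can occur in (\ref{E:modes}). This contradicts $U_x\not\equiv0$.
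\end{proof}

\section{Entire potentials}\label{S:entire}

We now move to imaginary infinity in a direction in which one of the $v_i$ dominates the others. There the equation $XF=0$ becomes linear in the other ones.

\subsection{Choice of the degeneration}
We use two classical facts.

{\it Borel's lemma} \cite[Lemma 2.4]{Hayman1}. If $\ell$ is continuous, increasing and at least $1$ on a half-line, then $\ell(\rho+1/\ell(\rho))\le2\ell(\rho)$ outside a set of finite measure.

{\it The Wiman--Valiron theorem} \cite{Hayman2}. Let $g$ be a non-constant entire function, let $n(r)$ be its central index, and let $z_r$ be a point of maximum modulus on $|z|=r$. Then, as $r\to\infty$ outside a set of finite logarithmic measure,
\[
g(z_re^\tau)=(1+o(1))\,e^{n(r)\tau}g(z_r)
\]
uniformly when $n(r)\tau$ stays bounded. For a polynomial this is elementary, with $n(r)=\deg g$.

Let $A=A(\rho)=\max_i\sup_{|\im x|\le\rho}|v_i(x)|$ and $\ell=\log A$. Each $v_i$ has the form $g(e^{i\omega x})+g^*(e^{-i\omega x})$ with $\omega>0$, where $g$ and $g^*$ are non-constant entire functions vanishing at $0$. Choose a sequence $\rho\to\infty$ which avoids all the exceptional sets, and along which the maximum defining $A$ is attained for the same index, say $i=1$. All limits are taken along this sequence or a subsequence.

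Write $v=v_1$. Since $v$ is real, its maximum modulus in the strip is attained on the line $\im x=-\rho$. We thus have points $x_0$ on this line and numbers $\nu\ge\omega$ such that $|v(x_0)|\sim A$ and, by Cauchy's formula,
\begin{equation}\label{E:WV}
v'(x_0+\tau)=(1+o(1))\,i\nu\,e^{i\nu\tau}\,v(x_0)
\end{equation}
uniformly when $\nu\tau$ stays bounded.

For functions $f$ on $\T$ depending on $\rho$, write $f=O^*(M)$ if
\[
\sum_{\xi=(\zeta,\eta)}(1+|\xi|)^a\,|\widehat f(\xi)|\,e^{\rho\zeta}\le M\,A^{o(1)}\qquad\text{for every }a .
\]
For polynomials in $p$ this is meant coefficientwise, and for a mode $f_\eta$ it refers to $f_\eta e^{i\eta y}$. These estimates can be multiplied and differentiated, and they bound $f$ on $\{\im x=-\rho,\ y\in\R\}$.

Cauchy's estimates and Borel's lemma give
\[
|\widehat V(\xi)|e^{\rho|\xi|}\le\min\big(A,\ A^2e^{-|\xi|/\ell}\big).
\]
So the frequencies of $V$ with $|\xi|>\ell^3$ contribute $o(1)$ to the sums above. Put $B=\max_\xi|\widehat U(\xi)|e^{\rho\zeta}$. Since $U$ is real and depends on $x$, it has a frequency with $\zeta>0$, and $B\to\infty$. Since $|\zeta|\le\vartheta|\xi|$ on the spectrum of $U$ and $\widehat U$ is bounded, $B\le CA^\vartheta$. Moreover
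\[
v=O^*(A),\qquad U=O^*(B).
\]
From now on $\eta$ denotes the ordinate of a frequency at which $B$ is attained. Then $|\eta|$ is bounded below and at most $\ell^3$. By (\ref{E:WV}) we also have $\nu=A^{o(1)}$.

Finally we replace $V$ by $V/A$ and $F^{(j)}$ by $A^{-j}F^{(j)}$, without changing the notation. This preserves (\ref{E:rec}), (\ref{E:WV}) and $P$. With
\[
\varepsilon=B/A,\qquad\delta=A^{\vartheta-1},
\]
we now have $v=O^*(1)$, $|v(x_0)|\to1$ and $U=O^*(\varepsilon)$, while $1/A=o(\varepsilon)$ and $\varepsilon\le C\delta$.

\subsection{The linearized equation}
Let $h=\frac12p_x^2+v$, $D=p_x\partial_x-v'\partial_{p_x}$ and $f=U_\eta$.

\begin{prop}\label{P:linear}
There are constants $\varphi_j$, independent of $\rho$ and not all zero, such that
\begin{equation}\label{E:linear}
\sum_j\varphi_j\,h^{(N-1-j)/2}\,(i/\eta)^j\,D^{j+1}f=O^*(\varepsilon\delta).
\end{equation}
The sum runs over $0\le j\le N-1$ with $j\equiv N-1\pmod2$.
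\end{prop}
\begin{proof}
For $j\ge1$ the means over $\T$ of $F^{(j)}$ and of $v^j$ are $O(1/A)$. Let $F_0$ be the mean of $F$ in $y$. Lemma \ref{L:basic} and induction on $j$ give
\[
F=O^*(1),\qquad F-F_0=O^*(\varepsilon).
\]
Averaging $XF=0$ in $y$ gives $DF_0=O^*(\varepsilon)$.

Define $P_0=P$ and $(j+1)p_xP_{j+1}=\partial_{p_x}P_j$. We claim that each $P_j$ is a polynomial and that $F_0^{(j)}=P_jv^j+O^*(\delta)$. If this holds for $j$, then
\[
p_x\,\partial_xF_0^{(j+1)}=v'v^j\,\partial_{p_x}P_j+O^*(\delta).
\]
Put $p_x=0$ and $x=x_0$. As $|v'v^j|(x_0)$ is bounded below, the fixed polynomial $\partial_{p_x}P_j$ vanishes at $p_x=0$. So $P_{j+1}$ is a polynomial. The function $F_0^{(j+1)}-P_{j+1}v^{j+1}$ has $x$-derivative $O^*(\delta)$ and mean $O(1/A)$, which proves the claim.

Since all the $P_j$ are polynomials, $P$ is even in $p_x$. Write $P=\Phi(\frac12p_x^2,p_y)$. Taylor's formula turns the claim into $F_0=\Phi(h,p_y)+O^*(\delta)$. Let $\Phi_1,\Phi_2$ be the partial derivatives of $\Phi$ at $(h,p_y)$. The mode $\eta$ of $XF=0$ then reads
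\[
(D+i\eta p_y)F_\eta=\Phi_1\,Df+i\eta\,\Phi_2f+O^*(\varepsilon\delta).
\]
Since $Dh=0$, it follows that
\begin{equation}\label{E:elim}
(D+i\eta p_y)(p_yF_\eta-\Phi_2f)=(p_y\Phi_1-\Phi_2)\,Df+O^*(\varepsilon\delta).
\end{equation}
Write $p_y\Phi_1-\Phi_2=\sum\varphi_jh^{(N-1-j)/2}p_y^j$. This polynomial is not zero, because it becomes $\pm J/p_x$ when $h$ is replaced by $\frac12p_x^2$.

The linear map $\sum g_jp_y^j\mapsto\sum(iD/\eta)^jg_j$ kills the image of $D+i\eta p_y$ and preserves the estimates $O^*$. Applying it to (\ref{E:elim}) gives (\ref{E:linear}).
\end{proof}

\subsection{Proof of Theorem \ref{T:two}}
We derive a contradiction from (\ref{E:linear}). Let $\lambda=\max(\nu,|\eta|)$. We may assume that $\eta/\lambda$ converges and that $\nu/\lambda\to a\in[0,1]$. Introduce variables $(z,w)$ and a function $\tilde v$ by
\[
x=x_0+\frac z{i\lambda},\qquad p_x=\mu w,\qquad\mu^2=-\frac\nu\lambda\,v(x_0),\qquad v(x)=v(x_0)\Big(1+\frac\nu\lambda\tilde v(z)\Big).
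\]
Then $\tilde v(0)=0$, and $\tilde v'\to e^{az}$ locally uniformly by (\ref{E:WV}). Moreover
\[
D=i\lambda\mu\,\widetilde D,\qquad\widetilde D=w\partial_z+\tilde v'\partial_w,\qquad h=v(x_0)\Big(1+\frac\nu\lambda\big(\tilde v-\tfrac12w^2\big)\Big).
\]

By (\ref{E:modes}), $f=\sum_{j\ge2}f_je^{\kappa_j\eta z/\lambda}$ with constants $f_j$. By the choice of $\eta$ we have $\max|f_j|=\varepsilon$, whereas $|f_j|=O(1/A)=o(\varepsilon)$ if $\kappa_j\eta\le0$. Let $M$ be the largest modulus at $z=0$ of the $z$-derivatives of $f$ of orders $1,\dots,k$. Inverting the Vandermonde matrix of the non-zero $\kappa_j$ gives
\[
c\,(|\eta|/\lambda)^k\varepsilon\le M\le C\varepsilon .
\]
The functions $(f-f|_{z=0})/M$ are killed by $\partial_z\prod_{j\geq2}(\partial_z-\kappa_j\eta/\lambda)$ and have bounded initial data. Along a subsequence they converge locally uniformly to a non-constant entire function $\tilde f$. There are two possibilities:
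\begin{enumerate}
\item[(a)] $\eta/\lambda\to0$. Then $a=1$ and $\tilde f$ is a polynomial.
\item[(b)] $\eta/\lambda\not\to0$. Then $M$ is comparable to $\varepsilon$, and $\tilde f$ is a constant plus a non-zero linear combination of exponentials $e^{\beta z}$ with $\beta>0$.
\end{enumerate}
In both cases $|\tilde f(z)|\to\infty$ as $z\to+\infty$ along the real axis. If $a=0$ we are in case (b), and the growth is exponential.

Now write (\ref{E:linear}) in the new variables. The term of index $j$ carries the constant factor
\[
\varphi_j\,v(x_0)^{(N-1-j)/2}\,(i/\eta)^j(i\lambda\mu)^{j+1}M,
\]
whose modulus is $\varepsilon A^{o(1)}$ when $\varphi_j\ne0$. Divide by the largest of these factors. For $z\in i\R$ and $w$ fixed, the point $x$ lies on $\im x=-\rho$ and $p_x$ is bounded. The right-hand side is then at most $\delta A^{o(1)}$, which tends to zero. Passing to the limit along a subsequence, we find constants $\gamma_j$, not all zero, such that
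\begin{equation}\label{E:limit}
\sum_j\gamma_j\,\big(e^{az}-\tfrac a2w^2\big)^{(N-1-j)/2}\,\big(w\partial_z+e^{az}\partial_w\big)^{j+1}\tilde f=0 .
\end{equation}
This holds for $z\in i\R$, hence for all $z$.

Let $z(\tau)$ be the real solution of $z''=e^{az}$ with $z(0)=z'(0)=0$, and put $w=z'$. Along it $e^{az}-\frac a2w^2=1$. By (\ref{E:limit}), the function $\tilde f(z(\tau))$ satisfies a non-trivial linear differential equation with constant coefficients. In particular it is $O(e^{C\tau})$ for $\tau\geq 0$. But if $a>0$, then
\[
z(\tau)=-\tfrac2a\log\cos\big(\tau\sqrt{a/2}\big)
\]
tends to $+\infty$ in finite time, and so does $|\tilde f(z(\tau))|$. If $a=0$, then $z(\tau)=\tau^2/2$ and $|\tilde f(z(\tau))|$ grows like $e^{c\tau^2}$ with $c>0$. In both cases we have a contradiction. Assumption $(*)$ is therefore impossible.\qed

\section{Tori of arbitrary dimension}\label{S:all}

\subsection{Averaging}
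Let $\Pi\subset\R^n$ be a subspace spanned by vectors of $\Sigma$, and write $p=p_\Pi+p_\perp$. Let $V_\Pi$ be the part of the Fourier series of $V$ supported on $\Pi$. Then $H_\Pi=\frac12|p_\Pi|^2+V_\Pi$ is a natural system on the quotient of $\T$ by the subtorus tangent to $\Pi^\perp$. We say that $\Pi$ is {\it rigid} if all the polynomial integrals of this system are polynomials in $H_\Pi$.

By Theorem \ref{T:two}, the plane spanned by an oblique pair of $\Sigma$ is rigid. The line spanned by a vector of $\Sigma$ is rigid as well. Indeed, in dimension one Lemma \ref{L:basic} and induction on the degree show that even integrals are polynomials in $H_\Pi$. If $F$ is an odd integral, then $F^2=\Psi(H_\Pi)$. Setting $p=0$ gives $\Psi(V_\Pi)\equiv0$, so $\Psi=0$.

\begin{lemma}\label{L:average}
If $\Pi$ is rigid, then the leading term $P$ of every polynomial integral $F$ of $H$ is a polynomial in $|p_\Pi|^2$ and $p_\perp$.
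\end{lemma}
\begin{proof}
Write $C^\infty(\T,\C)[p]=\mathcal P\oplus\mathcal P'$, where the Fourier series of the elements of $\mathcal P$ are supported on $\Pi$, and those of the elements of $\mathcal P'$ outside $\Pi$. The projection of $\Lambda^*$ to $\Pi^\perp$ is a lattice. We can therefore choose $\omega\in\Pi^\perp$ with $|\omega\cdot\xi|\ge c|\xi|^{-n}$ for all $\xi\in\Lambda^*\setminus\Pi$. Then $\omega\cdot\partial_q$ is zero on $\mathcal P$ and bijective on $\mathcal P'$.

Substitute $p+\omega/\epsilon$ for $p$, where $\epsilon$ is a formal parameter. If $N=\deg F$, the functions
\[
\mathbf H=\omega\cdot p+\tfrac\epsilon2|p|^2+\epsilon V,\qquad\mathbf F=\epsilon^NF(q,p+\omega/\epsilon)
\]
Poisson commute. Give $p$ degree $1$ and $\epsilon$ degree $-1$. Then $\mathbf F$ has degree at most $0$, and its part of degree $0$ is $P(\omega+\epsilon p)$.

We remove the $\mathcal P'$-component of $\mathbf H$ order by order in $\epsilon$, by the usual canonical transformations $\exp\{\,\cdot\,,\epsilon^j\chi_j\}$. Here $\chi_j$ is obtained, up to sign, by applying $(\omega\cdot\partial_q)^{-1}$ to the $\mathcal P'$-component of the coefficient of $\epsilon^j$. By induction, $\mathbf H-\omega\cdot p-\frac\epsilon2|p|^2$ and $\epsilon^j\chi_j$ have degree at most $-1$, and the bracket with $\epsilon^j\chi_j$ lowers degrees by at least two. In particular the part of degree $0$ of $\mathbf F$ does not change. In the end
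\[
\mathbf H=\omega\cdot p+\tfrac\epsilon2|p_\perp|^2+\epsilon\mathbf K,\qquad\mathbf K=H_\Pi+O(\epsilon)\in\mathcal P[[\epsilon]],
\]
where $\mathbf K-\frac12|p_\Pi|^2$ has degree at most $0$.

The $\mathcal P'$-component of $\mathbf F$ now commutes with $\mathbf H$. Its lowest coefficient in $\epsilon$ is killed by $\omega\cdot\partial_q$, so this component vanishes. Hence $\mathbf F$ commutes with $p_\perp$, and therefore with $\mathbf K$. Its lowest coefficient is a polynomial in $p_\perp$ whose coefficients are integrals of $H_\Pi$. By rigidity, the lowest term of $\mathbf F$ is $\epsilon^j\Psi_j(H_\Pi,p_\perp)$ for some polynomial $\Psi_j$. Subtract $\epsilon^j\Psi_j(\mathbf K,p_\perp)$, which has degree at most $0$, and iterate. We get $\mathbf F=\sum_j\epsilon^j\Psi_j(\mathbf K,p_\perp)$. Comparing the parts of degree $0$ shows that $P(\omega+\epsilon p)$ depends on $p_\Pi$ only through $|p_\Pi|^2$.
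\end{proof}

\subsection{Proof of Theorem \ref{T:all}}
Let $P$ be the leading term of a polynomial integral $F$, and let $\Gamma\subset\mathrm O(n)$ be the stabilizer of $P$. By Lemma \ref{L:average}, $\Gamma$ contains $\mathrm O(\Pi)$ for every rigid $\Pi$.

We claim that $\Gamma\supset\mathrm O(E_a)$ for $a=1,\dots,r$. Let $E$ be a subspace of maximal dimension among those spanned by vectors of $\Sigma_a$ and satisfying $\mathrm O(E)\subset\Gamma$. It is not zero, since lines are rigid. Suppose that $E\ne E_a$. By the definition of $\Sigma_a$, there are non-orthogonal vectors $\xi\in\Sigma_a\cap E$ and $\xi'\in\Sigma_a\setminus E$. They form an oblique pair, so the Lie algebra of $\Gamma$ contains the infinitesimal rotation $\xi\wedge\xi'$. Put $E'=E+\R\xi'$. This rotation lies in $\mathfrak{so}(E')$ but not in $\mathfrak{so}(E)$. As $\mathfrak{so}(E')/\mathfrak{so}(E)\simeq E$ is an irreducible representation of $\mathrm O(E)$, the Lie algebra of $\Gamma$ contains $\mathfrak{so}(E')$. Since $\mathrm O(E)$ contains a reflection, $\Gamma\supset\mathrm O(E')$. This contradicts the choice of $E$ and proves the claim.

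Consequently $P$ is a polynomial in $|p_1|^2,\dots,|p_r|^2$ and the coordinates of $p_0$. Subtracting from $F$ the same polynomial in $2H_1,\dots,2H_r$ and $p_0$ gives an integral of smaller degree. The theorem follows by induction.\qed

\begin{thebibliography}{99}

\bibitem{Bialy} M. L. Bialy, \emph{First integrals that are polynomial in the momenta for a mechanical system on the two-dimensional torus}, Funct. Anal. Appl. {\bf 21} (1987), 310--312.

\bibitem{DK} N. V. Denisova and V. V. Kozlov, \emph{Polynomial integrals of reversible mechanical systems with a two-dimensional torus as the configuration space}, Sb. Math. {\bf 191} (2000), 189--208.

\bibitem{DKT} N. V. Denisova, V. V. Kozlov and D. V. Treshchev, \emph{Remarks on polynomial integrals of higher degrees for reversible systems with toral configuration space}, Izv. Math. {\bf 76} (2012), 907--921.

\bibitem{Hayman1} W. K. Hayman, \emph{Meromorphic functions}, Clarendon Press, Oxford, 1964.

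\bibitem{Hayman2} W. K. Hayman, \emph{The local growth of power series: a survey of the Wiman--Valiron method}, Canad. Math. Bull. {\bf 17} (1974), 317--358.

\bibitem{Kozlov} V. V. Kozlov, \emph{Symmetries, topology and resonances in Hamiltonian mechanics}, Springer, Berlin, 1996.

\bibitem{KT} V. V. Kozlov and D. V. Treshchev, \emph{On the integrability of Hamiltonian systems with toral position space}, Math. USSR-Sb. {\bf 63} (1989), 121--139.

\bibitem{Mironov} A. E. Mironov, \emph{On polynomial integrals of a mechanical system on a two-dimensional torus}, Izv. Math. {\bf 74} (2010), 805--817.

\bibitem{PP} J. V. Pereira and L. Pirio, \emph{The classification of exceptional CDQL webs on compact complex surfaces}, arXiv:0806.3290.

\bibitem{Taniguchi} K. Taniguchi, \emph{On the symmetry of commuting differential operators with singularities along hyperplanes}, Int. Math. Res. Not. (2004), no. 36, 1845--1867.

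\end{thebibliography}

\end{document}
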